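\documentclass[notitlepage]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\Ex{\mathsf{E}}
\def\Pr{\mathsf{P}}
\def\la{\langle}
\def\ra{\rangle}
\def\tr{\operatorname{tr}}

\begin{document}

\title{Multiconic Optimization in a Polylogarithmic Expected Number of Interior-Point Iterations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We prove that the square-root factor in the complexity of interior-point algorithms disappears on average. We consider conic problems of dimension $N$ with a known central point and a uniformly distributed constraint subspace, whose dimension and codimension are proportional to $N$. For any direct product of small-dimensional cones, a path-following algorithm reaches accuracy $\varepsilon$ in $O(\sqrt{\ln N}\,\ln(N/\varepsilon))$ expected iterations. In Todd's Gaussian model of linear programming it finds an exact solution in $O(\ln^{3/2}N)$ expected iterations. For semidefinite programming the bound is $O(\ln(N/\varepsilon))$. An iteration needs one matrix factorization, and the usual worst-case bound is retained. The proof rests on an exact formula for the distribution of the data conditioned on a point of the central path. It makes no independence assumption about the iterates.

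\section{Introduction}

Since the work of Karmarkar \cite{Kar}, Renegar \cite{Ren}, and Nesterov and Nemirovskii \cite{NN}, the standard bound for interior-point algorithms (IPAs) has been $O(\sqrt\nu\ln(\nu/\varepsilon))$ iterations, where $\nu$ is the barrier parameter. E.-Nagy, Nesterov and Rig\'o \cite{ENR} recently obtained a bound of this type for a long-step target-following method in multiconic optimization, where the cone is a product of many small cones. Their estimate puts these problems on the same level as linear programming (LP).

In practice, the number of iterations grows at most logarithmically with the dimension, see \cite{Gon12}. Worst-case analysis cannot explain this, since classical IPAs need polynomially many iterations on some instances \cite{TY,DNT}. The barriers of Lee and Sidford \cite{LS} and of Song and Zhang \cite{SZ} replace $\nu$ by the number $m$ of equations, up to logarithmic factors, which leaves a factor $\sqrt m$. The recently announced strongly polynomial algorithms for LP \cite{OAI,SP} remove the dependence on the data, but have a large exponent in the dimension.

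A probabilistic explanation has been sought for more than three decades. Mizuno, Todd and Ye \cite{MTY} observed that if the scaled constraint subspace were uniformly distributed at \emph{every} iteration, then $\sqrt\nu$ could be replaced by $\nu^{1/4}$ or by $\ln\nu$, depending on the method. As they point out, this is a heuristic: all these subspaces are determined by the same data. Todd \cite{Todd} introduced Gaussian models for a rigorous analysis. The rigorous bounds for these and related models, due to Ye \cite{Ye}, Anstreicher et al.\ \cite{AJPY}, and Dunagan, Spielman and Teng \cite{DST}, control the logarithmic factor and keep a factor of at least $\sqrt\nu$. Dedieu, Malajovich and Shub \cite{DMS} bounded the average total curvature of the central path, but this does not bound the number of iterations. To the best of our knowledge, no polylogarithmic average-case bound has been proved in these models.

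In this paper, we prove such a bound (Theorem \ref{th-main}). It covers LP, all products of small cones, symmetric or not, and semidefinite programming (SDP) with one large block. Our constants are polynomial in the size of the small cones and in $N/\min\{m,N-m\}$. Thus the result is polylogarithmic as long as these two quantities are.

The proof has two parts. First, we give an IPA whose number of iterations is governed by the length of the central path in a local \emph{maximum} norm. Its clipped corrections are related to Gondzio's multiple centrality correctors \cite{Gon96} and to the quadratic extensions of barriers used by Kathuria, Liu and Sidford \cite{KLS}. Second, we show that the velocity of the path is spread evenly over the cones. The main tool is Theorem \ref{th-dom}: a suitable combination of the primal and dual solutions of a random monotone system has a Gaussian direction, up to a polynomial factor in the density. Integrating over pairs of data and solutions follows the Blaschke--Petkantschin formulas \cite{SW} and the analysis of homotopy methods by Shub and Smale \cite{SS}. Gaussian behaviour of this kind is familiar, in asymptotic form, from approximate message passing \cite{RSF}.

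Section \ref{sc-not} collects the standard facts that we use. Section \ref{sc-model} describes the model and states the main theorem, and Section \ref{sc-alg} gives the algorithm. The integral formulas are derived in Section \ref{sc-law} and applied to the central path in Section \ref{sc-speed}. Section \ref{sc-compl} completes the complexity analysis. We close with some open questions.

\section{Notation and standard facts}\label{sc-not}

Let $K$ be a proper cone in a space $\E$ of dimension $N$. Let $F$ be a logarithmically homogeneous self-concordant barrier for $K$ with parameter $\nu$, and let $F_*(s)=\max_x[-\la s,x\ra-F(x)]$ be the dual barrier for $K^*$. We write $\|h\|_x=\la\nabla^2F(x)h,h\ra^{1/2}$, and $\|\cdot\|_x^*$ for the dual norm. We treat two cases, each with a second local norm $|h|_x\le\|h\|_x$.

\begin{itemize}
\item[(M)] $K=K_1\times\dots\times K_n$ and $F(x)=\sum_iF^i(x_i)$. Each $K_i$ has dimension at most $q$, and each $F^i$ is a barrier as above with parameter $1\le\nu_i\le q$. Here $|h|_x=\max_i\|h_i\|_{x_i}$.
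\item[(S)] $K=\mathbb S^n_+$ and $F(x)=-\ln\det x$, so that $\nu=n$. Here $|h|_x$ is the spectral norm of $x^{-1/2}hx^{-1/2}$, and we put $q=1$.
\end{itemize}

\subsection*{Self-concordant barriers}

The following facts \cite{NN,Nes} hold for $F$, for $F_*$, and for each factor in case (M). We have $\nabla^2F(x)x=-\nabla F(x)$ and $\|x\|_x^2=\nu$. The relation $s=-\mu\nabla F(x)$ is equivalent to $x=-\mu\nabla F_*(s)$, and it implies $\nabla^2F_*(s)=\mu^{-2}[\nabla^2F(x)]^{-1}$. Moreover,
\begin{align}
\|z\|_x&\le-\la\nabla F(x),z\ra,\quad z\in K,\label{eq-rec}\\
\la\nabla F(y)-\nabla F(x),y-x\ra&\ge\frac{\|y-x\|_x^2}{1+\|y-x\|_x}.\label{eq-mon}
\end{align}
If $r=|h|_x<1$, then $x+h\in\operatorname{int}K$ and
\begin{equation}\label{eq-stab}
(1-r)\|z\|_x\le\|z\|_{x+h}\le\frac{\|z\|_x}{1-r},\qquad (1-r)|z|_x\le|z|_{x+h}\le\frac{|z|_x}{1-r}.
\end{equation}
In case (M) this is self-concordance, applied to each block. In case (S) it follows from $(1-r)x\preceq x+h\preceq(1+r)x$.

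\subsection*{Gaussian vectors}

The letter $g$ denotes a standard Gaussian vector. Besides the usual tail bounds for Gaussian and chi variables and Hoeffding's inequality, we use three results.
\begin{itemize}
\item[(G1)] If $B\succeq0$, then $\Pr\{\la g,Bg\ra<\tr B-2\sqrt{\lambda\tr B^2}\}\le\exp(-\lambda)$, see \cite[Lemma 1]{LM}.
\item[(G2)] There is an absolute constant $c_*>0$ with the following property. If a subset $S$ of the unit sphere satisfies $\Ex\sup_{z\in S}\la g,z\ra\le c_*\sqrt m$, then a uniform subspace of codimension $m$ meets $S$ with probability at most $2\exp(-c_*m)$. This is Gordon's escape theorem \cite[Theorem 9.4.7]{Ver}.
\item[(G3)] A symmetric $n\times n$ matrix with independent centered Gaussian entries of variance at most one has spectral norm $O(\sqrt n)$, both in expectation and with probability $1-4\exp(-n)$, see \cite[Corollary 4.4.8]{Ver}.
\end{itemize}

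\section{The random multiconic problem}\label{sc-model}

Consider the problem $\min\{\la c,x\ra:\ Ax=Ae,\ x\in K\}$, where $e\in\operatorname{int}K$ is the point of its central path with parameter $\mu=1$. Then $c$ can be replaced by $-\nabla F(e)$. We identify $\E$ with $\E^*$ by the scalar product $\nabla^2F(e)$, so that
\[
\nabla^2F(e)=\nabla^2F_*(e)=I,\qquad \nabla F(e)=\nabla F_*(e)=-e.
\]
In case (S), after a congruence, $e$ is the identity matrix. With $L=\ker A$, the problem becomes
\begin{equation}\label{prob}
\min\{\la e,x\ra:\ x\in(e+L)\cap K\}.
\end{equation}
Thus a problem with a given central point is described by a subspace. We give $L$ the \emph{uniform distribution} on the subspaces of codimension $m$ and dimension $k=N-m$, where $1\le m<N$. Equivalently, $A$ is an $m\times N$ matrix with independent standard Gaussian entries.

\begin{example}\label{ex-LP}
For $K=\R^N_+$, $F(x)=-\sum_j\ln x_j$ and the all-ones vector $e$, we get the problem $\min\{e^Tx:\ Ax=Ae,\ x\ge0\}$ with Gaussian $A$. This is Todd's model \cite{Todd} in which the prescribed primal and dual feasible points are both equal to $e$.
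\end{example}

Put $\kappa=N/\min\{m,k\}\ge2$. From now on, $C$ and $c$ are positive quantities which may change from line to line and satisfy $C,1/c\le(\kappa q)^{O(1)}$. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$.

\begin{theorem}\label{th-main}
Let $\exp(-N)\le\varepsilon\le\frac12$ and $T=\ln(2\nu/\varepsilon)$. Algorithm \ref{alg} finds a feasible point of (\ref{prob}) whose value is within $\varepsilon$ of the optimum. Each iteration factorizes one $m\times m$ matrix and solves $O(\ln^2(2\nu))$ systems with it. The number of iterations $\mathcal N$ has the following properties.
\begin{itemize}
\item[(a)] For every $L$, we have $\mathcal N\le40\sqrt\nu\,T+1$.
\item[(b)] In case (M), $\Ex\,\mathcal N\le C\sqrt{\ln N}\,T$. Moreover, $\Pr\{\mathcal N>C\sqrt{\lambda+\ln N}\,T\}\le\exp(-\lambda)$ for all $\lambda\ge1$.
\item[(c)] In case (S), $\Ex\,\mathcal N\le CT$.
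\item[(d)] In Example \ref{ex-LP}, let the algorithm run until the $m$ largest components of $x$ form an optimal basis. Then $\Ex\,\mathcal N\le C\ln^{3/2}N$.
\end{itemize}
\end{theorem}

The test in (d) costs one more factorization per iteration.

The central path of (\ref{prob}) is the unique solution of
\begin{equation}\label{eq-cp}
x(\mu)\in e+L,\qquad s(\mu)\in e+L^\perp,\qquad s(\mu)=-\mu\nabla F(x(\mu)).
\end{equation}
A dot denotes the derivative in $\ln\mu$. For $x=x(\mu)$, put $D=[\nabla^2F(x)]^{-1/2}$. Differentiating (\ref{eq-cp}), we obtain
\begin{equation}\label{eq-tan}
\dot x+D^2\dot s/\mu=x,\qquad \dot x\in L,\quad \dot s\in L^\perp.
\end{equation}
In terms of the scaled vectors $u=D^{-1}\dot x$, $v=D\dot s/\mu$ and $\hat e=D^{-1}x=Ds/\mu$, this gives $u+v=\hat e$ and $\la u,v\ra=0$. We define the \emph{speed} and the \emph{length} of the path by
\[
\sigma(\mu)=|\dot x(\mu)|_{x(\mu)},\qquad \ell(T)=\int_0^T\sigma(\exp(-\tau))\,d\tau.
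\]
We always have $\sigma(\mu)\le\|u\|\le\|\hat e\|=\sqrt\nu$.

\section{Clipped corrections and algorithmic scheme}\label{sc-alg}

For a strictly feasible $x$, let
\[
R_xz=\arg\min_{h\in L}\Big\{\la z,h\ra+\tfrac12\|h\|_x^2\Big\}.
\]
This linear operator vanishes on $L^\perp$ and satisfies $\|R_xz\|_x\le\|z\|_x^*$. Applying it requires one system with the matrix $A[\nabla^2F(x)]^{-1}A^*$.

Let $[h]_x$ be the projection of $h$ onto $\{z:\ |z|_x\le\frac18\}$ in the norm $\|\cdot\|_x$. In case (M) it shortens the blocks that are too long. In case (S) it truncates the eigenvalues of $x^{-1/2}hx^{-1/2}$.

A \emph{trial} of the step $\theta\in[0,\frac12]$ at $(x,\mu)$ sets $\mu_+=\mu\exp(-\theta)$. Starting from $h=0$, it applies the map
\[
\Phi(h)=R_x\Big(e/\mu_++\nabla F(x+[h]_x)-\nabla^2F(x)[h]_x\Big)
\]
$\lceil\log_3(200\sqrt\nu)\rceil$ times. Denote the result by $h(\theta)$. The step is \emph{accepted} if $|h(\theta)|_x\le\frac1{10}$.

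\begin{lemma}\label{lm-step}
Let $x$ be strictly feasible and $\|x-x(\mu)\|_x\le\frac1{50}$.
\begin{itemize}
\item[(i)] If $\theta$ is accepted, then $x_+=x+h(\theta)$ is strictly feasible and $\|x_+-x(\mu_+)\|_{x_+}\le\frac1{50}$.
\item[(ii)] If $\int_{\mu_+}^\mu\sigma(\tau)\,d\tau/\tau\le\frac1{20}$, then $\theta$ is accepted.
\end{itemize}
\end{lemma}

\begin{proof}
By (\ref{eq-stab}), on the set $|h|_x\le\frac18$ the map $h\mapsto\nabla F(x+h)-\nabla^2F(x)h$ is Lipschitz from $\|\cdot\|_x$ to $\|\cdot\|_x^*$ with constant $(8/7)^2-1<\frac13$. Hence $\Phi$ is a $\frac13$-contraction of $L$. Let $h_*$ be its fixed point. For $h\in L$ with $|h|_x\le\frac18$, the equation $\Phi(h)=h$ means that $e/\mu_++\nabla F(x+h)\in L^\perp$, that is, $x+h=x(\mu_+)$.

Since $e/\mu+\nabla F(x(\mu))\in L^\perp$, we have
\[
\Phi(0)=\exp(\theta)R_x\big(\nabla F(x)-\nabla F(x(\mu))\big)-(\exp(\theta)-1)R_x\nabla F(x).
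\]
So $\|\Phi(0)\|_x\le1.65\cdot\frac43\cdot\frac1{50}+0.65\sqrt\nu\le\sqrt\nu$. Therefore $\|h_*\|_x\le2\sqrt\nu$ and $\|h(\theta)-h_*\|_x\le\frac1{100}$. If $\theta$ is accepted, then $|h_*|_x\le0.11<\frac18$. Hence $x+h_*=x(\mu_+)$, and (i) follows from (\ref{eq-stab}).

For (ii), let $r(\tau)=|x(\tau)-x(\mu)|_{x(\mu)}$. While $r<1$, its derivative in $\ln(1/\tau)$ is at most $\sigma(\tau)/(1-r)$ almost everywhere, by (\ref{eq-stab}). Hence $r-r^2/2\le\frac1{20}$ and $r\le0.052$ on $[\mu_+,\mu]$. It follows that $|x(\mu_+)-x|_x\le0.052/0.98+0.02<0.09$. Thus $h_*=x(\mu_+)-x$ and $|h(\theta)|_x\le\frac1{10}$.
\end{proof}

\begin{algorithm}[H]
\caption{Path following with clipped corrections}\label{alg}
\begin{algorithmic}
\STATE $(x,\mu):=(e,1)$.
\WHILE{$\mu>\varepsilon/(2\nu)$}
\STATE Factorize $A[\nabla^2F(x)]^{-1}A^*$ and try $\theta:=\frac12$.
\IF{this step is rejected}
\STATE Bisect $[0,\frac12]$, keeping an accepted left end and a rejected right end, until the interval has length at most $1/(40\sqrt\nu)$. Let $\theta$ be its left end.
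\ENDIF
\STATE $(x,\mu):=(x+h(\theta),\ \mu\exp(-\theta))$.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{corollary}\label{cor-len}
The output of Algorithm \ref{alg} is $\varepsilon$-optimal, every step has $\theta\ge1/(40\sqrt\nu)$, and
\[
\mathcal N\le2T+1+40\,\ell(T+\tfrac12).
\]
\end{corollary}

\begin{proof}
By Lemma \ref{lm-step}(i), the assumption of that lemma holds at every iteration. The value $\la e,x(\mu)\ra$ is within $\nu\mu$ of the optimum, and $\la e,x-x(\mu)\ra=\la s(\mu),x-x(\mu)\ra\le\mu\sqrt\nu$. This proves the first claim.

A rejected step spans a piece of the path of length more than $\frac1{20}$. Since $\sigma\le\sqrt\nu$, every step found by bisection spans a length of at least $\frac1{40}$, and so $\theta\ge1/(40\sqrt\nu)$. There are at most $2T+1$ steps with $\theta=\frac12$.
\end{proof}

It remains to estimate $\sigma(\mu)$ for a fixed $\mu$. The difficulty is that the scaling $D$ depends on $L$.

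\section{Monotone systems on a random subspace}\label{sc-law}
In this section $\E$ is any Euclidean space of dimension $N=k+m$ with $k,m\ge2$, and $L$ is a uniform $k$-dimensional subspace. The symbol $\delta(Q(z))\,dz$ denotes the surface measure on $\{Q=0\}$ divided by $\|\nabla Q\|$. The area of the unit sphere in $\R^j$ is $\omega_j=2\pi^{j/2}/\Gamma(j/2)$.

For orthogonal nonzero vectors $a,b$, put $W=\{a,b\}^\perp$. Let $\Pr_{a,b}$ and $\Ex_{a,b}$ refer to the subspace $L=\R a\oplus L'$, where $L'\subset W$ is uniform of dimension $k-1$. For an operator $\Sigma\succ0$, let $\Sigma|_M$ be its compression to a subspace $M$, and let
\[
\Sigma^{a,b}=\Big(\Sigma-\frac{\Sigma bb^*\Sigma}{\la b,\Sigma b\ra}\Big)\Big|_W.
\]
This is a Schur complement of $\Sigma|_{a^\perp}$. Therefore
\begin{equation}\label{eq-schur}
\det(\Sigma|_{\R b\oplus M})=\frac{\la b,\Sigma b\ra}{\|b\|^2}\det(\Sigma^{a,b}|_M),\qquad M\subset W.
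\end{equation}
A Schur complement is the inverse of a compression of the inverse. So Cauchy's interlacing theorem, used twice, gives for every monotone $\phi\ge0$
\begin{equation}\label{eq-inter}
0\le\tr\phi(\Sigma)-\tr\phi(\Sigma^{a,b})\le2\sup\phi.
\end{equation}

\begin{lemma}\label{lm-det}
Let $\Sigma\succ0$ act on a space of dimension $d$. Let $M$ be a uniform subspace of dimension $j$, and $X=\det(\Sigma|_M)$. Then $\Ex X=E_j(\Sigma)/\binom dj$, where $E_j$ is the $j$th elementary symmetric function of the eigenvalues. Moreover, $(\Ex X^2)^{1/2}\le(j+1)\Ex X$.
\end{lemma}

\begin{proof}
Assume that $\Sigma$ is diagonal, and let $M$ be the row space of a Gaussian $j\times d$ matrix $G$. By the Cauchy--Binet formula,
\[
X\det(GG^*)=\det(G\Sigma G^*)=\sum_{|S|=j}\det(\Sigma_{SS})\,(\det G_S)^2.
\]
The two factors on the left are independent. Taking expectations and comparing with the case $\Sigma=I$, we get the first claim.

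The variable $(\det G_S)^2$ is distributed as a product of independent variables $\chi_1^2,\dots,\chi_j^2$. So the ratio of its $L^2$ and $L^1$ norms is $\prod_{i\le j}(1+2/i)^{1/2}\le j+1$. By Minkowski's inequality the sum obeys the same bound. This ratio is at least one and is multiplicative over independent factors, so the bound also holds for $X$.
\end{proof}

Let $U\ni0$ be open and convex, and let $\psi:U\to\E$ be a $C^1$ map with symmetric derivative $\Sigma=\Sigma(b)\succ0$. Consider the system
\begin{equation}\label{eq-sys}
a+\psi(b)=h,\qquad a\in L,\quad b\in L^\perp\cap U.
\end{equation}
We assume that it has a unique solution for every $L$ and every $h$ in an open set $\Omega$. We fix $h\in\Omega$ with $h\ne\psi(0)$.

\begin{lemma}\label{lm-law}
Put $c_0=\omega_k\omega_m/(\omega_N\omega_{N-1})$. For every measurable $\varphi\ge0$, the solution of (\ref{eq-sys}) satisfies
\begin{equation}\label{eq-law}
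\Ex\,\varphi(L,b)=c_0\int_U\frac{\Ex_{a,b}\big[\varphi(L,b)\det(\Sigma|_{L^\perp})\big]}{\|a\|^{m-1}\|b\|^{k-1}}\,\delta(\la a,b\ra)\,db,\qquad a=h-\psi(b).
\end{equation}
\end{lemma}

\begin{proof}
For every measurable $\Psi\ge0$, we have
\[
\Ex\int_L\int_{L^\perp}\Psi(L,a,b)\,db\,da=c_0\iint\frac{\Ex_{a,b}\Psi(L,a,b)}{\|a\|^{m-1}\|b\|^{k-1}}\,\delta(\la a,b\ra)\,db\,da.
\]
Indeed, both measures are invariant under the orthogonal group, which acts transitively on the triples with given $r=\|a\|$ and $r'=\|b\|$. Both have the radial part $\omega_k\omega_mr^{k-1}r'^{\,m-1}dr\,dr'$.

For fixed $L$, the map $(a,b)\mapsto a+\psi(b)$ has Jacobian $\det(\Sigma|_{L^\perp})$. Take
\[
\Psi=\beta(a+\psi(b))\,\varphi(L,b)\det(\Sigma|_{L^\perp}),
\]
where $\beta$ is supported in $\Omega$, and introduce the variable $a+\psi(b)$ on both sides. This proves (\ref{eq-law}) for almost every right-hand side in $\Omega$.

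Now let $\varphi$ be continuous, with compact support in $\{b\ne0,\ \psi(b)\ne h\}$. The gradient of $\la h-\psi(b),b\ra$ is $a-\Sigma b$. It is nonzero on the surface of integration, because $\la a-\Sigma b,b\ra<0$ there. Hence both sides of (\ref{eq-law}) are continuous at our $h$, and they coincide. Finally, each of the events $a=0$ and $b=0$ forces a fixed nonzero vector to lie in $L^\perp$ or $L$. So these events have probability zero.
\end{proof}

\begin{corollary}\label{cor-cond}
For every set $\mathcal A$ of subspaces, $\Pr\{L\in\mathcal A\mid b\}\le m\,\Pr_{a,b}(\mathcal A)^{1/2}$.
\end{corollary}

\begin{proof}
By (\ref{eq-law}) and (\ref{eq-schur}), the conditional density of $L$ with respect to $\Pr_{a,b}$ is proportional to $\det(\Sigma^{a,b}|_M)$, where $M=L^\perp\cap W$ has dimension $m-1$. Apply Lemma \ref{lm-det} and the Cauchy--Schwarz inequality.
\end{proof}

We now compare the solution with a Gaussian vector. Let $\chi_k,\chi_m$ be chi variables, independent of each other and of $L$, and define
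\begin{equation}\label{eq-t}
t=\frac{\|a\|}{\|b\|}\cdot\frac{\chi_k}{\chi_m},\qquad \zeta=a-tb,\qquad p=\frac{E_{m-1}(\Sigma^{a,b}/t)}{\det(I+\Sigma^{a,b}/t)}.
\end{equation}
The number $p\in(0,1]$ is the probability of exactly $m-1$ successes in $N-2$ independent trials, whose success probabilities are the eigenvalues of $\Sigma^{a,b}(\Sigma^{a,b}+tI)^{-1}$.

\begin{theorem}\label{th-dom}
For every measurable $\varphi\ge0$,
\[
\Ex\Big[\frac1p\,\varphi\Big(t,\frac\zeta{\|\zeta\|}\Big)\Big]\le\sqrt{mk}\int_0^\infty\Ex\,\varphi\Big(\tau,\frac g{\|g\|}\Big)\frac{d\tau}\tau.
\]
\end{theorem}

\begin{proof}
Put $c_1=\Gamma(N/2)/(\Gamma(k/2)\Gamma(m/2))$. Given $b$, the density of $t$ with respect to $dt/t$ is $2c_1\|a\|^m\|b\|^kt^k\|\zeta\|^{-N}$. By Lemma \ref{lm-law}, the joint law of $(b,t)$ is
\begin{equation}\label{eq-joint}
2c_0c_1\|a\|\|b\|\,t^k\,\Ex_{a,b}\det(\Sigma|_{L^\perp})\;\|\zeta\|^{-N}\delta(\la a,b\ra)\,db\,\frac{dt}t.
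\end{equation}

We first estimate the determinant. Let $\bar a=a/\|a\|$, $\bar b=b/\|b\|$, $f=t(\Sigma+tI)^{-1}$ and $Z=\Sigma+t(I-\bar b\bar b^*)$. By (\ref{eq-schur}) and Lemma \ref{lm-det},
\[
\binom{N-2}{m-1}\Ex_{a,b}\det(\Sigma|_{L^\perp})=p\,t^{1-k}\la\bar b,\Sigma\bar b\ra\det(\Sigma^{a,b}+tI)=p\,t^{1-k}\det(Z|_{a^\perp}).
\]
Recall that $\det(Y|_{a^\perp})=\det Y\cdot\la\bar a,Y^{-1}\bar a\ra$ for $Y\succ0$. From $Z\preceq\Sigma+tI$, we get
\[
t\det(Z|_{a^\perp})\le\det(\Sigma+tI)\,\la\bar a,f\bar a\ra.
\]
From $Z\succeq t\bar a\bar a^*$, we get
\[
t\det(Z|_{a^\perp})\le\det Z=\det(\Sigma+tI)\,\la\bar b,(I-f)\bar b\ra.
\]
Take the geometric mean of these bounds, and put $R=t^{-1}\la a,fa\ra+t\la b,(I-f)b\ra$. Then
\begin{equation}\label{eq-detb}
2\|a\|\|b\|\,t^k\,\Ex_{a,b}\det(\Sigma|_{L^\perp})\le\binom{N-2}{m-1}^{-1}p\,R\det(\Sigma+tI).
\end{equation}

Next we change variables. For fixed $t$, the map $b\mapsto\zeta=h-\psi(b)-tb$ is injective, and its Jacobian has absolute value $\det(\Sigma+tI)$. In the new variable, $da=(I-f)\,d\zeta$ and $db=-t^{-1}f\,d\zeta$. Hence the function $Q(\zeta)=\la a,b\ra$ satisfies
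\[
\la\nabla Q(\zeta),\zeta\ra=\la(I-f)(a-tb),b\ra-t^{-1}\la a,f(a-tb)\ra=Q-R.
\]
Every open ray from the origin meets $\{Q=0\}$ at most once. Indeed, let $\zeta_2=r\zeta_1$ with $r>0$ be two different points of this set, and put $\gamma=\la a_1,b_2\ra+\la a_2,b_1\ra$. Strict monotonicity of $\psi$ gives $-\gamma=\la a_2-a_1,b_2-b_1\ra<0$. On the other hand, $a_2-ra_1=t(b_2-rb_1)$ gives $-r\gamma=\la a_2-ra_1,b_2-rb_1\ra\ge0$, a contradiction.

Therefore, in polar coordinates,
\[
\int\varphi(t,\zeta/\|\zeta\|)\,R\,\|\zeta\|^{-N}\delta(Q)\,d\zeta\le\omega_N\,\Ex\,\varphi(t,g/\|g\|).
\]
Together with (\ref{eq-joint}) and (\ref{eq-detb}), this proves the theorem with the constant
\[
c_0c_1\omega_N\binom{N-2}{m-1}^{-1}=\frac{2\,\Gamma(\frac{m+1}2)\Gamma(\frac{k+1}2)}{\Gamma(\frac m2)\Gamma(\frac k2)}=\Ex\chi_m\,\Ex\chi_k\le\sqrt{mk}.\]
The first equality follows from the duplication formula for $\Gamma$.
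\end{proof}

\section{The speed of the central path}\label{sc-speed}

Throughout this section we fix $\mu$ with $\exp(-N)/(4\nu)\le\mu<1$, so that $\ln(1/\mu)\lesssim N$. We may assume $N\ge C$, because otherwise the bound $\sigma\le\sqrt\nu$ suffices. Put
\[
x=x(\mu),\qquad s=s(\mu),\qquad a=x-e,\qquad b=s-e.
\]
Then (\ref{eq-cp}) is the system (\ref{eq-sys}) with
\begin{equation}\label{eq-first}
\psi(b)=\mu\nabla F_*(e+b),\qquad \Sigma=D^2/\mu,\qquad \Omega=-\operatorname{int}K,\qquad h=-e\ne-\mu e=\psi(0).
\end{equation}
By Corollary \ref{cor-cond}, we can fix $x$ and estimate probabilities under $\Pr_{a,b}$.

The relation $\la a,b\ra=0$ gives
\begin{equation}\label{eq-l1}
\la e,x+s\ra=\nu(1+\mu)\le2\nu.
\end{equation}
In case (M), the operator $D$ is block diagonal, and
\begin{equation}\label{eq-Di}
\|D_i\|\le\la e_i,x_i\ra,\qquad \mu\|D_i^{-1}\|\le\la e_i,s_i\ra.
\end{equation}
Indeed, if $\|z\|_{x_i}\le1$, then $x_i\pm z\in K_i$, and (\ref{eq-rec}) at $e_i$ gives $2\|z\|\le\|x_i+z\|+\|x_i-z\|\le2\la e_i,x_i\ra$. The second inequality is the same statement for the dual barrier. In case (S), the eigenvalues of $D$ are $\sqrt{x_ix_j}$, $i\le j$, where $x_i$ are the eigenvalues of $x$. Thus, in both cases,
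\begin{equation}\label{eq-trD}
\tr D\lesssim N,\qquad \tr D^{-1}\lesssim N/\mu.
\end{equation}

\subsection*{A Gaussian representation of the velocity}

For $t>0$, define
\[
f=t(D^2+tI)^{-1},\qquad w=f(I-f),\qquad \hat a=\frac a{\la a,fa\ra^{1/2}},\qquad \hat b=\frac b{\la b,(I-f)b\ra^{1/2}}.
\]
We call $t$ \emph{$\gamma$-balanced} if $|\tr(I-f)-m|\le\gamma N$.

\begin{lemma}\label{lm-rep}
There is an interval $\mathcal I=[c\mu^2,C]$ with the following property. Fix $x$ and a number $\gamma\asymp1$. Let $\mathcal G_t\subset\E$, $t\in\mathcal I$, be a measurable family of sets of Gaussian measure at least $1-\eta$. Then, outside an event of $\Pr_{a,b}$-probability at most $CN^2(\eta+\exp(-cN))$, we have
\begin{equation}\label{eq-rep}
u=f\hat e+\xi,\qquad \xi=w^{1/2}(\rho g+\alpha\hat a+\beta\hat b)
\end{equation}
for some $\gamma$-balanced $t\in\mathcal I$, some $g\in\mathcal G_t$, and some $\rho\ge0$ and $\alpha,\beta\in\R$. Any such representation satisfies
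\begin{align}
\|\xi\|^2&=\la\hat e,w\hat e\ra+\la(I-2f)\hat e,\xi\ra,\label{eq-quad}\\
\sqrt{\alpha^2+\beta^2}&\le|\la w^{1/2}\hat a,\hat e\ra|+|\la w^{1/2}\hat b,\hat e\ra|+\rho|\la f\hat a,g\ra|+\rho|\la(I-f)\hat b,g\ra|.\label{eq-ab}
\end{align}
\end{lemma}

\begin{proof}
Write $\dot x=y+\alpha'a$ and $\dot s/\mu=y'+\beta'b$, where $y\in L'$ and $y'\in W\cap L'^\perp$. The scalar product of (\ref{eq-tan}) with $b$ determines $\beta'$. Substituting it and projecting onto $W$, we obtain
\[
y+(D^2)^{a,b}y'=h',
\]
where $h'\in W$ depends only on $x$. This is a system of the form (\ref{eq-sys}) in $W$, with dimensions $k-1$ and $m-1$.

Suppose that $h'\ne0$, and apply Theorem \ref{th-dom} to this system. Now $p$ is the probability of $m-2$ successes and $k-2$ failures. By (\ref{eq-inter}), the expected numbers of successes and failures are at most
\[
\tr(I-f)\le\frac{\tr D}{2\sqrt t}\qquad\text{and}\qquad \tr f\le\frac{\sqrt t\,\tr D^{-1}}2.
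\]
The probability of $j$ successes is at most $(3M/j)^j$, where $M$ is their expected number. Hence, by (\ref{eq-trD}),
\[
p\le\min\big\{(C_1/\sqrt t)^{m-2},\ (C_1\sqrt t/\mu)^{k-2}\big\},\qquad 1\le C_1\lesssim1.
\]
Put $\mathcal I=[\mu^2/(9C_1^2),\,9C_1^2]$. Taking for $\varphi$ the last bound on $p$, restricted to $t\notin\mathcal I$, we get $\Pr_{a,b}\{t\notin\mathcal I\}\lesssim N\exp(-cN)$.

Note that $\int_{\mathcal I}dt/t\lesssim N$. If $t$ is not $\gamma$-balanced, then by (\ref{eq-inter}) the expected number of successes differs from $m-2$ by at least $\gamma N-6$. So $p\lesssim\exp(-\gamma^2N/2)$ by Hoeffding's inequality, and such $t\in\mathcal I$ occur with probability at most $CN^2\exp(-cN)$.

The cone generated by the projection of $\mathcal G_t$ onto $W$ has Gaussian measure at least $1-\eta$. So the event that $t\in\mathcal I$ and $y-ty'$ lies outside this cone has probability at most $CN^2\eta$.

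Outside these three events,
\[
Du-tD^{-1}v=\dot x-t\dot s/\mu=\sqrt t\,z,\qquad z=\rho g+\alpha\hat a+\beta\hat b.
\]
Together with $u+v=\hat e$, this is (\ref{eq-rep}). If $h'=0$, then $y=y'=0$, and the same holds with $\rho=0$ and the value $t\in\mathcal I$ for which $\tr(I-f)=m$.

Equation (\ref{eq-quad}) is the relation $\la u,v\ra=0$. Further,
\[
\dot x=\sqrt t\,\big(w^{1/2}\hat e+(I-f)z\big),\qquad \dot s/\mu=\big(w^{1/2}\hat e-fz\big)/\sqrt t.
\]
Put $\vartheta=\la\hat a,f\hat b\ra=-\la\hat a,(I-f)\hat b\ra$. The relations $\la\dot s,a\ra=\la\dot x,b\ra=0$ become
\[
\alpha+\vartheta\beta=\la w^{1/2}\hat a,\hat e\ra-\rho\la f\hat a,g\ra,\qquad
\beta-\vartheta\alpha=-\la w^{1/2}\hat b,\hat e\ra-\rho\la(I-f)\hat b,g\ra.
\]
The squares of the left-hand sides add up to $(1+\vartheta^2)(\alpha^2+\beta^2)$, which gives (\ref{eq-ab}).
\end{proof}

\subsection*{Regular points}

The terms with $\hat a$ and $\hat b$ in (\ref{eq-rep}) come from the conditioning on $x$. To bound them, we need some information about $x$.

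Define the $n$ \emph{sizes} of $z\in\E$ as the norms of its blocks in case (M), and as the absolute values of its eigenvalues in case (S). Let $\|z\|_1$ be their sum. We call $x$ \emph{regular} if it satisfies the conclusion of the next lemma.

\begin{lemma}\label{lm-reg}
With probability at least $1-C\exp(-cN)$, we have $\|a\|,\|b\|\lesssim\sqrt n$, and each of the vectors $x-\mu e$ and $s-\mu e$ has at least $cn$ sizes which are at least $c(1-\mu)$.
\end{lemma}

\begin{proof}
For $\gamma\in(0,1)$, let $S$ be the set of unit vectors $\theta e+z'$ with $\theta\in\R$ and $\|z'\|_1\le\gamma\sqrt n$. Since $\|e\|_1\ge n$, we have $|\theta|\le2/\sqrt n$ and $\|z'\|\lesssim1$. In case (M), we split the blocks according to whether $\|g_i\|\le\gamma^{-1/2}$ and get
\[
\la g,z'\ra\le\gamma^{-1/2}\|z'\|_1+\|z'\|\Big(\gamma\sum_i\|g_i\|^4\Big)^{1/2}.
\]
In case (S), $\la g,z'\ra$ is at most $\|z'\|_1$ times the spectral norm of $g$, and we use (G3). In both cases $\Ex\sup_{z\in S}\la g,z\ra\lesssim1+\sqrt{\gamma N}$. By (G2), for a suitable $\gamma\asymp1$, with the stated probability
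\[
\|z-\theta e\|_1\ge\gamma\sqrt n\,\|z\|\qquad\text{for all }z\in L\cup L^\perp,\ \theta\in\R.
\]
By (\ref{eq-rec}) and (\ref{eq-l1}), $\|a\|_1,\|b\|_1\lesssim n$. So the choice $\theta=0$ gives the first claim.

Now let $y=e+z$ with $z\in L\cup L^\perp$. Then $\sqrt n\|z\|\lesssim\|y\|_1$. Hence $n\le\|y\|_1+\sqrt n\|z\|\lesssim\|y\|_1$ and $\sqrt n\|y\|\lesssim\|y\|_1$. By the Cauchy--Schwarz inequality, at least $\|y\|_1^2/(4\|y\|^2)\gtrsim n$ sizes of $y$ are at least $\|y\|_1/(2n)\gtrsim1$. Apply this to $z=a/(1-\mu)$ and $z=b/(1-\mu)$.
\end{proof}

We use coordinates $j=1,\dots,N$ in an orthonormal eigenbasis of $D$, with eigenvalues $d_j$. In case (M), each basis vector is chosen inside one block. In case (S), we diagonalize $x$ and use the standard basis. In both cases $|e_j|,|\hat e_j|\le\sqrt q$. Put
\[
r_j=\sqrt{w_j}\,(|\hat a_j|+|\hat b_j|).
\]
Since $w\preceq f$ and $w\preceq I-f$, we have $\sum_jr_j^2\le4$.

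\begin{lemma}\label{lm-est}
Let $x$ be regular and $t\in\mathcal I$.
\begin{itemize}
\item[(i)] At least $cn$ eigenvalues of $D$ are $\asymp1$, and at least $cn$ are $\asymp\mu$. In case (S), the same is true for the eigenvalues of $x$.
\item[(ii)] Both $\la a,fa\ra$ and $\la b,(I-f)b\ra$ are $\gtrsim(1-\mu)^2n$.
\item[(iii)] $\displaystyle r_j\lesssim\frac{\sqrt{w_j}+\sqrt t+\mu/\sqrt t}{(1-\mu)\sqrt n}\lesssim\frac1{(1-\mu)\sqrt n}$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (S), the matrices $a$ and $b$ are diagonal, and $D$ acts on diagonal matrices exactly as it does for the cone $\R^n_+$. So it suffices to treat case (M). We first show that
\begin{equation}\label{eq-block}
\|x_i-\mu e_i\|\le9q\,\|D_ib_i\|.
\end{equation}
Put $\Delta=\|D_ib_i\|/\mu=\|\nabla F^i(\mu e_i)-\nabla F^i(x_i)\|^*_{x_i}$. If $\Delta\le\frac14$, then (\ref{eq-mon}) gives $\|x_i-\mu e_i\|_{x_i}\le\frac43\Delta$. By (\ref{eq-stab}), $\|x_i-\mu e_i\|/\mu=\|x_i-\mu e_i\|_{\mu e_i}\le2\Delta$. If $\Delta>\frac14$, then (\ref{eq-rec}) gives
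\[
\|x_i\|\le\la e_i,x_i\ra=\nu_i\mu-\la b_i,x_i\ra\le\mu(q+\sqrt q\,\Delta).
\]
So (\ref{eq-block}) holds in both cases.

By regularity, (\ref{eq-l1}) and Markov's inequality, at least $cn$ blocks satisfy both $\|x_i-\mu e_i\|\gtrsim1-\mu$ and $\la e_i,x_i+s_i\ra\lesssim1$. Take such a block. By (\ref{eq-Di}), the eigenvalues of $D_i$ lie in $[c\mu,C]$. Since $t\lesssim1$, we have $I-f\succeq cD_i^2$ on this block. Summing over these blocks and using (\ref{eq-block}), we obtain the bound for $b$ in (ii). Moreover, $x_i=D_i\hat e_i$ gives
\[
1=\mu+(1-\mu)\lesssim\mu+\|x_i\|\lesssim\|D_i\|,
\]
which proves the first half of (i).

Exchanging the primal and dual problems replaces $(x,a,D,t,f)$ by $(s,b,\mu D^{-1},\mu^2/t,I-f)$. This gives the other halves of (i) and (ii).

Finally, $a_j=d_j\hat e_j-e_j$ and $b_j=\mu\hat e_j/d_j-e_j$. Since $d_j\sqrt{w_j}\le\sqrt t$ and $\sqrt{w_j}/d_j\le1/\sqrt t$, claim (iii) follows from (ii).
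\end{proof}

\subsection*{Products of small cones}

\begin{theorem}\label{th-M}
In case (M), for every $\lambda\ge1$,
\[
\Pr\Big\{\sigma(\mu)>C\Big(\sqrt{\lambda+\ln N}+\frac1{1-\mu}\Big)\Big\}\le\exp(-\lambda).
\]
\end{theorem}

\begin{proof}
It is enough to show that $\sigma(\mu)\lesssim\sqrt\lambda+1/(1-\mu)$ outside an event of probability $CN^3\exp(-\lambda/2)$, and then to replace $\lambda$ by $2\lambda+C\ln N$. We may assume $\lambda\le cN$, since $\sigma\le\sqrt\nu$. Fix a regular $x$ and $t\in\mathcal I$.

Near the optimum, a few weights $w_j$ may dominate all the others, so we truncate them. Let $J$ index the $\lceil64\lambda\rceil$ largest weights, and let $w_*$ be the smallest of these. Put
\[
\bar w_j=\min\{w_j,w_*\},\qquad V=\sum_j\bar w_j\ge64\lambda w_*.
\]
By Lemma \ref{lm-est}(i), at least $cn$ weights are $\gtrsim t$, and at least $cn$ are $\gtrsim\mu^2/t$. As $|J|\le cn$, we get $V\gtrsim N(t+\mu^2/t)\ge N\mu$. Consequently,
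\begin{equation}\label{eq-sumr}
\sum_{j\notin J}r_j\lesssim\sqrt V,\qquad \sum_{j\in J}r_j\le2\sqrt{|J|}\lesssim\sqrt\lambda.
\end{equation}
For $\mu\le\frac12$, the first bound follows from Lemma \ref{lm-est}(iii) and the Cauchy--Schwarz inequality. For $\mu>\frac12$, it follows from $\sum_jr_j\le2\sqrt N$.

Let $\mathcal G_t$ consist of the vectors $g$ with two properties.
\begin{itemize}
\item[1.] $|\la z,g\ra|\le\sqrt{2\lambda}\,\|z\|$ when $z$ is a basis vector, $f\hat a$, $(I-f)\hat b$, or the part of $w^{1/2}(I-2f)\hat e$ outside $J$.
\item[2.] The squared distance from $\bar w^{1/2}g$ to the span of $\bar w^{1/2}\hat a$ and $\bar w^{1/2}\hat b$ is at least $V/2$.
\end{itemize}
This squared distance is a form $\la g,Bg\ra$ with $\tr B\ge V-2w_*$ and $\tr B^2\le w_*V$. By (G1), the complement of $\mathcal G_t$ has measure at most $\eta=(2N+7)\exp(-\lambda)$.

Suppose that (\ref{eq-rep}) holds with $g\in\mathcal G_t$. The second property gives
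\begin{equation}\label{eq-rho}
\rho\sqrt V\le\sqrt2\,\|\xi\|.
\end{equation}
The first property, together with (\ref{eq-ab}) and (\ref{eq-sumr}), gives
\begin{equation}\label{eq-ab2}
|\alpha|+|\beta|\lesssim\sqrt V+(1+\rho)\sqrt\lambda.
\end{equation}
In (\ref{eq-quad}), we treat the coordinates inside and outside $J$ separately:
\begin{align*}
\|\xi\|^2&\le q(V+|J|)+\sqrt{q|J|}\,\|\xi\|+\rho\sqrt{2\lambda qV}+\sqrt q\,(|\alpha|+|\beta|)\sum_{j\notin J}r_j\\
&\lesssim V+\lambda+\sqrt\lambda\,\|\xi\|.
\end{align*}
Hence $\|\xi\|^2\lesssim V+\lambda$.

If $V\le\lambda$, then $|\xi_j|\lesssim\sqrt\lambda$ for all $j$. If $V>\lambda$, then $\rho\lesssim1$ by (\ref{eq-rho}), and $|\alpha|+|\beta|\lesssim\sqrt N$ by (\ref{eq-ab2}). In this case Lemma \ref{lm-est}(iii) gives
\[
|\xi_j|\le\rho|g_j|+(|\alpha|+|\beta|)r_j\lesssim\sqrt\lambda+\frac1{1-\mu}.
\]
In both cases $\sigma(\mu)\le\sqrt q\,(1+\max_j|\xi_j|)$ satisfies the required bound.

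By Lemma \ref{lm-rep}, this bound fails with $\Pr_{a,b}$-probability at most $CN^3\exp(-\lambda)$. Corollary \ref{cor-cond} and Lemma \ref{lm-reg} complete the proof.
\end{proof}

\subsection*{The semidefinite cone}

For one large matrix cone, the off-diagonal entries keep $\tr w$ proportional to $N$. This removes the logarithm.

\begin{theorem}\label{th-S}
In case (S), $\Pr\{\sigma(\mu)>C/(1-\mu)\}\le C\exp(-cn)$.
\end{theorem}

\begin{proof}
We first show that, for a suitable $\gamma\asymp1$, with probability $1-C\exp(-cN)$ the point $x$ is regular and
\begin{equation}\label{eq-trw}
\tr w\gtrsim N\quad\text{for every $\gamma$-balanced }t\in\mathcal I.
\end{equation}
For regular $x$, Lemma \ref{lm-est}(i) gives at least $cN$ pairs $i\le j$ with $x_ix_j\asymp\mu$. Thus $\tr w\gtrsim N$ whenever $t\asymp\mu$. This proves (\ref{eq-trw}) for $\mu>\frac12$.

Let $\mu\le\frac12$. Apply Theorem \ref{th-dom} to the nonlinear system (\ref{eq-first}), and let $t_0$ be $\mu$ times its variable $t$ from (\ref{eq-t}). For regular $x$, we have $\|a\|\asymp\|b\|\asymp\sqrt n$ by Lemmas \ref{lm-reg} and \ref{lm-est}(ii). So, with probability $1-C\exp(-cN)$, the point $x$ is regular and $t_0$ lies in a fixed interval $[c_2\mu,C_2\mu]$.

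Choose $c_3\asymp1$ so that $\tr w\ge c_3N$ for all regular $x$ and all $t\in[c_2\mu/2,2C_2\mu]$. Put $\gamma=c_3/4$. If $t_0$ is not $\gamma$-balanced, then $p\lesssim\exp(-\gamma^2N/2)$ by (\ref{eq-inter}) and Hoeffding's inequality. Therefore, by Theorem \ref{th-dom}, $t_0$ is also $\gamma$-balanced, outside an event of probability $C\exp(-cN)$.

The derivative of $\tr(I-f)$ in $\ln t$ is $-\tr w$. Since $c_3\ln2>2\gamma$, every $\gamma$-balanced $t$ lies in $[t_0/2,2t_0]$. This proves (\ref{eq-trw}).

Fix such an $x$. For $\gamma$-balanced $t\in\mathcal I$, let $\mathcal G_t$ consist of the vectors $g$ with three properties.
\begin{itemize}
\item[1.] $|\la f\hat a,g\ra|\le\sqrt n$ and $|\la(I-f)\hat b,g\ra|\le\sqrt n$.
\item[2.] The squared distance from $w^{1/2}g$ to the span of $w^{1/2}\hat a$ and $w^{1/2}\hat b$ is at least $\frac12\tr w$.
\item[3.] The matrix $w^{1/2}g$ has spectral norm at most $C\sqrt n$.
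\end{itemize}
For other $t$, put $\mathcal G_t=\E$. By (G1), (G3) and (\ref{eq-trw}), we can take $\eta=C\exp(-cn)$.

Suppose that (\ref{eq-rep}) holds. Here $\hat e=e$, so $\|\xi\|\le2\sqrt n$. The second property and (\ref{eq-trw}) give $\rho\lesssim n^{-1/2}$. Then (\ref{eq-ab}) gives $|\alpha|+|\beta|\lesssim\sqrt n$. The matrices $f\hat e$, $w^{1/2}\hat a$ and $w^{1/2}\hat b$ are diagonal. Hence the spectral norm of $u$ satisfies
\[
\sigma(\mu)\le1+C\rho\sqrt n+(|\alpha|+|\beta|)\max_jr_j\lesssim\frac1{1-\mu}.
\]
It remains to apply Lemma \ref{lm-rep} and Corollary \ref{cor-cond}.
\end{proof}

\section{Complexity analysis and exact termination}\label{sc-compl}

For part (d) of Theorem \ref{th-main}, we need a lower bound on the positive components of the optimal solution. Bounds of this kind were used for finite termination in \cite{Ye,AJPY}. In our model there is a short proof.

\begin{lemma}\label{lm-LP}
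In Example \ref{ex-LP}, let $0<\eta<1$. With probability at least $1-mk\eta$, there is an optimal basis whose basic variables and nonbasic reduced costs are all at least $\eta$.
\end{lemma}

\begin{proof}
For an $m$-element index set $B$, put $Y_B=A_B^{-1}A_{B^c}$. The basic variables are $e+Y_Be$, and the reduced costs are $e-Y_B^Te$. Let
\[
\mathcal P=\{Y\in\R^{m\times k}:\ e+Ye\ge0,\ e-Y^Te\ge0\}.
\]
The basis is optimal if $Y_B\in\mathcal P$, and it has the required property if $Y_B\in(1-\eta)\mathcal P$.

Given $A_B$, the matrix $Y_B$ is a centered Gaussian, so its density decreases along rays. Hence
\[
\Pr\{Y_B\in(1-\eta)\mathcal P\}\ge(1-\eta)^{mk}\,\Pr\{Y_B\in\mathcal P\}.
\]
Sum over $B$. The events on the left are disjoint, because a primal and dual nondegenerate optimal basis is unique. At least one event on the right occurs almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
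An iteration makes $O(\ln(2\nu))$ trials, each with $O(\ln(2\nu))$ systems. Correctness and (a) follow from Corollary \ref{cor-len}.

Put $X(\tau)=\big(\sigma(\mu)-C/(1-\mu)\big)_+$ for $\mu=\exp(-\tau)$. Since $\sigma\le\sqrt\nu$ and $1/(1-\mu)\le1+1/\tau$, Corollary \ref{cor-len} gives
\[
\mathcal N\lesssim T+\int_0^{T+1/2}\big(\min\{\sqrt\nu,1/\tau\}+X(\tau)\big)\,d\tau\lesssim T+\int_0^{T+1/2}X(\tau)\,d\tau.
\]
All these values of $\mu$ lie in the range of Section \ref{sc-speed}.

In case (M), Theorem \ref{th-M} gives $(\Ex X(\tau)^\lambda)^{1/\lambda}\lesssim\sqrt{\lambda+\ln N}$ for all $\lambda\ge1$. By Minkowski's inequality, $(\Ex\,\mathcal N^\lambda)^{1/\lambda}\lesssim\sqrt{\lambda+\ln N}\,T$. Taking $\lambda=1$ gives the expectation in (b), and Markov's inequality gives the tail bound.

In case (S), Theorem \ref{th-S} gives $\Ex X(\tau)\le C\sqrt n\exp(-cn)\lesssim1$. This proves (c).

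For (d), let $(x^*,s^*)$ be the optimal pair, and let $\eta_*$ be the smallest component of $x^*+s^*$. From $\la x(\mu)-x^*,s(\mu)-s^*\ra=0$, we get $\la x(\mu),s^*\ra+\la x^*,s(\mu)\ra=N\mu$. Thus $x_j(\mu)\ge\eta_*/N$ for basic $j$, and $x_j(\mu)\le N\mu/\eta_*$ for nonbasic $j$. The iterate satisfies $|x_j-x_j(\mu)|\le x_j/50$. So the optimal basis is found once $\mu\le\eta_*^2/(2N^2)$.

By (b) with $\varepsilon=N^{-7}$, or by (a) if $N$ is bounded, the value $\mu\le N^{-8}/2$ is reached in at most $C\ln^{3/2}N$ expected iterations. By Corollary \ref{cor-len}, at most $1+80\sqrt N\,\big(\ln(N^{-3}/\eta_*)\big)_+$ further iterations are needed. By Lemma \ref{lm-LP}, the expectation of the last factor is at most $mkN^{-3}\le1/N$.
\end{proof}

\begin{remark}
For LP, the behaviour of the classical predictor-corrector method is described by the curvature integral of Sonnevend, Stoer and Zhao \cite{SSZ}. In our notation it is $\int_0^T\|u\circ v\|^{1/2}d\tau$, where $\circ$ is the componentwise product. Since $\|u\circ v\|\le\sigma\sqrt N$, the above estimates and the Cauchy--Schwarz inequality bound its expectation by $C(N\ln N)^{1/4}T$. This is the exponent $1/4$ anticipated in \cite{MTY}.
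\end{remark}

\section{Conclusion and future research}

For uniformly distributed constraint subspaces of proportional dimension, the central path has polylogarithmic expected length in the local maximum norm. A polynomial IPA can follow it in a proportional number of iterations. In this model, multiconic and semidefinite problems obey the same polylogarithmic iteration bound as LP.

Several questions remain open. Our bounds are not polylogarithmic when $m$ or $N-m$ is much smaller than $N$, and they do not cover products that mix large and small cones. The proof uses rotational invariance and a central starting point, so sparse data and infeasible starts need new arguments. It would also be interesting to prove a polylogarithmic bound for the long-step methods of \cite{MTY,ENR}, which do not use clipping.

\end{document}
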